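\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Im}{\operatorname{Im}}

\title[An almost quadratic Yoccoz inequality for all periods]{An almost quadratic Yoccoz inequality for all periodic orbits in the quadratic family}
\author{Claude}
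\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $f_c(z)=z^2+c$ has a connected Julia set and a repelling orbit of period $n$ with multiplier $\rho$ and rotation number $p/q$, $q\ge2$. We prove that $|\log\rho-2\pi ip/q|\le Cn(\log q)^{14}/q^2$, where $C$ is an absolute constant. Up to the logarithm, this replaces $q$ by $q^2$ in the Pommerenke--Levin--Yoccoz inequality, uniformly over all hyperbolic components of the Mandelbrot set.
\end{abstract}
\maketitle

\section{Introduction}

Let $\M$ be the Mandelbrot set of the family
$$
f_c(z)=z^2+c,\qquad c\in\bbC.
$$
If $c\in\M$, then finitely many external rays land at each repelling point of period $n$, and $f_c^{\circ n}$ permutes them like a rotation by some fraction $p/q$ of a full turn. This fraction, taken in lowest terms, is the \textit{rotation number} of the orbit.

On a hyperbolic component $W$ of $\M$, the multiplier of the attracting orbit is a conformal coordinate. One would like to use the same coordinate to measure the limbs attached to $W$~\cite{Le2,Le3}. This raises two questions. The first is how far the inverse of the multiplier extends; it is the reason why Firsova and Gorbovickis~\cite{FG} study critical points of the multipliers. The second is how much the multiplier varies on a limb. On the $p/q$-limb the orbit has rotation number $p/q$, and the Pommerenke--Levin--Yoccoz inequality~\cite{Po,Le1,Hu} gives
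\begin{equation}\label{PLY}
\Big|\log\rho-2\pi i\frac pq\Big|\le\frac{2n\log2}{q}
\end{equation}
for a suitable logarithm of its multiplier $\rho$. Our main result concerns the second question.

\begin{thmx}\label{thmA}
There is an absolute constant $C$ with the following property. Let $c\in\M$, and let $\rho$ be the multiplier of a repelling orbit of $f_c$ with period $n$ and rotation number $p/q$, where $q\ge2$. Then, for a suitable value of the logarithm,
$$
\Big|\log\rho-2\pi i\frac pq\Big|\le C\,\frac{n(\log q)^{14}}{q^2}.
$$
\end{thmx}

In particular, the Lyapunov exponent of such an orbit is at most $C(\log q)^{14}/q^2$, whatever its period. The factor $n$ is needed when $q$ is bounded, since $f_{-2}$ has orbits with rotation number $1/2$ and multiplier $-2^n$.

For the main cardioid, the bound $O(1/q^2)$ was conjectured by Milnor~\cite{Mi1}. The closest earlier work is that of Kapiamba~\cite{Kap}. He proved two-sided bounds of order $1/q^2$ when the continued fraction of $p/q$ has bounded length, for the main cardioid and for certain satellite components, with constants depending on that length. Thus the exponent $2$ in Theorem~\ref{thmA} cannot be increased. Other scaling results were obtained by renormalization near Siegel parameters of periodic type~\cite{DLS,DL1} and for rotation numbers of high type~\cite{CS}. A renormalization theory for all rotation numbers is being developed in~\cite{DL2,DLL}. Theorem~\ref{thmA} restricts neither the rotation number nor the component. The uniformity in the component does not follow from the case $n=1$ by straightening, unless one has suitable a priori bounds for all renormalizations. We use no such bounds.

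Let $L(W,p/q)$ denote the $p/q$-limb of $W$. Starting from~\eqref{PLY}, Levin~\cite{Le2} proved that its diameter is $O(4^n/|p|)$ for $|p/q|\le1/2$. Theorem~\ref{thmA} gives the conjectured power of $q$ for every component.

\begin{thmx}\label{thmB}
For every $n\ge1$ there is a constant $C_n$ such that, for every hyperbolic component $W$ of period $n$ and every $p/q\in(0,1)$,
$$
\diam L(W,p/q)\le C_n\frac{(\log q)^{14}}{q^2}.
$$
\end{thmx}

We expect the logarithms to be unnecessary, but our argument does not remove them. It also does not apply to general polynomials of higher degree.

As in~\cite{Kap}, we surround a limb by pieces of parameter rays and estimate the multiplier there. On these rays the critical point escapes, after about $N$ iterates of $f_c^{\circ n}$, say. A large disk punctured at the critical orbit then has hyperbolic area of order $nN$ away from its outer boundary. By a length--area argument, it follows that many compositions of inverse branches reduce large distances to their square roots. The continued fraction of the rotation number lets us bound one basic distance $R$ by a few such reduced distances, and we arrive at an inequality of the form $R\le(\log N+\log R)^{C}\sqrt R$. Bounding a degeneration in terms of itself is in the spirit of Kahn's work~\cite{Ka}. The final step, a comparison of areas in the quotient torus, is taken from Yoccoz's proof of~\eqref{PLY}.

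The paper is organized as follows. Section~\ref{sec:statement} recalls the combinatorics of limbs and states Theorem~\ref{thm:ray}, an estimate along parameter rays. In Section~\ref{sec:branches} we introduce the two inverse branches used throughout. In Section~\ref{sec:proofs} we prove all three theorems, assuming Lemma~\ref{lem:key}. Section~\ref{sec:crossings} constructs short paths in the dynamical plane from the continued fraction, and Section~\ref{sec:distances} uses them to prove Lemma~\ref{lem:key}.

\section{Statement of results}\label{sec:statement}

Let $G_c$ be the Green's function of $f_c$, and let $G_\M(c)=G_c(c)$. The value of $G_c$ at a point is called its \textit{potential}. If $c\notin\M$, the B\"ottcher coordinate is univalent on $\{G_c>G_c(0)\}$, so every point of this set has an \textit{angle} in $\bbR/\bbZ$. The angle of the point $c$ is the angle of the parameter ray through $c$.

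Let $W$ be a hyperbolic component of period $n\ge2$. We use the following facts from~\cite{DH,Mi2}. Two parameter rays, with angles $0<t_0<t_1<1$, land at the root of $W$. These angles have exact period $n$ under doubling, and their orbits avoid $(t_0,t_1)$. If $c\notin\M$ has angle in $(t_0,t_1)$, then the dynamical rays with angles $t_0$ and $t_1$ are unbroken and land at a common point. For $n=1$ we put $t_0=0$ and $t_1=1$. In all cases we set
$$
I=[t_0,t_1],\qquad A_\eps(\omega)=t_\eps+2^{-n}(\omega-t_\eps),\quad \eps\in\{0,1\}.
$$
Then $|I|\ge2^{-n}$, and $A_0,A_1\colon I\to I$ are inverse branches of multiplication by $2^n$.

For $\theta\in(0,1)$ and $x\in[0,1)$ define
$$
T_\theta(x)=\lim_{j\to\infty}A_{\eps_1}\circ\dots\circ A_{\eps_j}(t_0),\qquad \eps_j=\lfloor x+j\theta\rfloor-\lfloor x+(j-1)\theta\rfloor,
$$
and let $t(\theta)=T_\theta(\theta)$. These are the Sturmian angles of~\cite{BS}, tuned by $W$. The function $T_\theta$ is non-decreasing, and
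\begin{equation}\label{eq:T}
T_\theta(x)=\begin{cases}A_0(T_\theta(x+\theta)),&x<1-\theta,\\ A_1(T_\theta(x+\theta-1)),&x\ge1-\theta.\end{cases}
\end{equation}
The next proposition collects the classical description of limbs.

\begin{proposition}[\cite{DH,Do,BS,Mi2}]\label{prop:wake}
Let $p/q\in(0,1)$, and let $t_-<t_+$ be the one-sided limits of $t(\theta)$ at $\theta=p/q$. The parameter rays with angles $t_\pm$ land at the point of $\partial W$ where the multiplier is $e^{2\pi ip/q}$. They bound an open wake $\mathcal W$, and $L(W,p/q)=\overline{\mathcal W}\cap\M$. For $c\in\mathcal W$, the dynamical rays with angles $t_\pm$ are unbroken and land at a common repelling point. Its orbit depends holomorphically on $c$ and is the continuation of the attracting orbit of $W$ through the root of $\mathcal W$.

If $c\in\M$, then every repelling orbit of $f_c$ with period $n$ and rotation number $p/q$, $q\ge3$, arises in this way from some $W$ of period $n$.
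\end{proposition}

Let $c\notin\M$ have angle $t\in(t_0,t_1)$. The preimage of the ray segment from $c$ to infinity divides the plane into two halves. It assigns an \textit{itinerary} to each point of the Julia set, and to each angle whose orbit avoids $t$. Every itinerary belongs to exactly one point of the Julia set. The angles $t_0$ and $t_1$ have the same itinerary. Let $\mathbf h$ be its first $n$ symbols, and let $\mathbf g$ be the block obtained from $\mathbf h$ by changing the last symbol.

\begin{definition}
We denote by $\alpha(c)$ the point with itinerary $\mathbf g\mathbf g\mathbf g\cdots$, and by $\lambda(c)$ the derivative of $f_c^{\circ n}$ at $\alpha(c)$.
\end{definition}

Periodic points never lie on the dividing curve, so $\alpha$ and $\lambda$ are holomorphic functions of $c$. Theorems~\ref{thmA} and~\ref{thmB} will be deduced from the following result. From now on, $C$ denotes absolute constants that may change from line to line.

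\begin{theorem}\label{thm:ray}
Let $W$ be a hyperbolic component of period $n$, and let $\theta\in(0,1)$ be irrational. Suppose that $c$ lies on the parameter ray with angle $t(\theta)$, and that
$$
2^{-n(\nu+1)}|I|<G_\M(c)\le2^{-n\nu}|I|
$$
for an integer $\nu\ge12$. Let $q$ be the denominator of a convergent of $\theta$, with $2\le q\le\nu+2$. Then $\lambda(c)=e^{2\pi i\tau}$, where
$$
|\tau-\theta|\le C\Big(\frac{n(\log\nu)^{14}}{\nu^2}+\frac1{q\nu}\Big).
$$
\end{theorem}

\begin{remark}
No arithmetic condition is imposed on $\theta$. For almost every $\theta$ and all large $\nu$ one can take $q\ge\nu/(\log\nu)^2$, and then the second term may be dropped.
\end{remark}

\section{The periodic point as a fixed point of an inverse branch}\label{sec:branches}

Fix $W$ and a parameter $c\notin\M$ with angle $t\in(t_0,t_1)$. We write $f=f_c$, $F=f^{\circ n}$, $G=G_c$, $\alpha=\alpha(c)$ and $\lambda=\lambda(c)$.

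The ray segments from the points $f^{\circ j}(c)$, $j\ge0$, to infinity will be called \textit{slits}. Their complement $\hat U$ is a simply connected domain that omits $c$ and contains its own preimage. Hence every block of $n$ symbols defines a univalent branch of $F^{-1}$ from $\hat U$ to itself. Let
$$
g,h\colon\hat U\to\hat U
$$
be the branches defined by $\mathbf g$ and $\mathbf h$. They have disjoint images, $g(\alpha)=\alpha$, and $g'(\alpha)=1/\lambda$.

\begin{lemma}\label{lem:angles}
\textup{(i)} For $0<j<n$, the arcs $2^jA_0(I)$ and $2^jA_1(I)$ are disjoint from $(t_0,t_1)$.

\textup{(ii)} Let $\omega\in I$. If $\omega<t$, then the itineraries of $A_0(\omega)$ and $A_1(\omega)$ begin with $\mathbf h$ and $\mathbf g$ respectively. If $\omega>t$, they begin with $\mathbf g$ and $\mathbf h$ respectively.
\end{lemma}
\begin{proof}
The arc $2^jA_0(I)$ starts at $2^jt_0\notin[t_0,t_1)$. If it met $(t_0,t_1)$, it would contain $t_0$ in its interior. Then $2^{n-j}t_0$ would lie in $(t_0,t_1)$, which is impossible. The case of $A_1$ is symmetric.

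The $j$-th symbol of a moving angle $\omega'$ switches exactly when $2^j\omega'$ passes through $t$. For $\omega=t_\eps$, the first $n$ symbols of $A_\eps(\omega)$ form the block $\mathbf h$. As $\omega$ moves across $I$, the first $n-1$ of them stay the same by (i), and the last one switches at $\omega=t$.
\end{proof}

\begin{lemma}\label{lem:identify}
In the notation of Proposition~\ref{prop:wake}, if $c\in\mathcal W\setminus\M$, then the rays with angles $t_\pm$ land at $\alpha(c)$.
\end{lemma}
\begin{proof}
Let $\theta=p/q$. Comparing digits, we see that $t_+=T_\theta(\theta)$ and $t_-=T_\theta(\theta-0)$. Since $t_-<t<t_+$, the argument of $A_0$ in~\eqref{eq:T} is greater than $t$, and the argument of $A_1$ is smaller than $t$. By Lemma~\ref{lem:angles}, every angle $T_\theta(x)$ has itinerary $\mathbf g\mathbf g\mathbf g\cdots$. An unbroken ray has the same itinerary as its landing point.
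\end{proof}

Now suppose that $t=t(\theta)$ with $\theta$ irrational. Then $T_\theta$ is strictly increasing, and it is continuous at the fractional parts $\{j\theta\}$, $j\ge1$. For $\omega\in I$, let $P(\omega)$ be the Lebesgue measure of $\{x: T_\theta(x)\le\omega\}$. The function $P\colon I\to[0,1]$ is continuous and non-decreasing, $P^{-1}(\theta)=\{t\}$, and~\eqref{eq:T} gives
\begin{equation}\label{eq:P}
P\circ A_0=\max(P-\theta,0),\qquad P\circ A_1=\min(P+1-\theta,1).
\end{equation}

The point $z_j=F^{\circ(j-1)}(c)$, $j\ge1$, has angle $T_\theta(\{j\theta\})$, at which $P$ equals $\{j\theta\}$. By Lemma~\ref{lem:angles}(i), no other point of the critical orbit has angle in $(t_0,t_1)$. In particular, the sector
$$
\Sigma=\{z: G(z)>G(c),\ \text{the angle of $z$ lies in }(t_0,t_1)\}
$$
contains no critical values of $F$. So there are two branches of $F^{-1}$ on $\Sigma$ that act on angles as $A_0$ and $A_1$, and we denote them by the same letters. On a ray in $\Sigma$ that contains no slit, they coincide with $g$ and $h$ in the order given by Lemma~\ref{lem:angles}(ii).

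\section{Proofs of the main theorems}\label{sec:proofs}

The following lemma is proved in Sections~\ref{sec:crossings} and~\ref{sec:distances}.

\begin{lemma}\label{lem:key}
Under the assumptions of Theorem~\ref{thm:ray}, let $\theta>1/2$. Then there are integers $b\ge\nu/5$ and $b'$, and a number $\tau$ with $e^{2\pi i\tau}=\lambda(c)$, such that
$$
\Big|\theta-\frac{b'}b\Big|\le\frac C{q\nu}\qquad\text{and}\qquad |b'-b\tau|^2\le Cn(\log\nu)^{14}\,|\Im\tau|.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
Complex conjugation replaces $W$ by its mirror image and $\theta$ by $1-\theta$, so we may assume that $\theta>1/2$. Since $|\Im\tau|\le|\tau-b'/b|$, the second inequality of Lemma~\ref{lem:key} gives $|\tau-b'/b|\le Cn(\log\nu)^{14}/b^2$. It remains to add the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For $q<14$ the statement follows from~\eqref{PLY}, so let $q\ge14$. By Proposition~\ref{prop:wake}, the parameter lies in a wake $\mathcal W$, and $\rho$ extends to a holomorphic function on $\mathcal W$. By Lemma~\ref{lem:identify}, $\rho=\lambda$ on $\mathcal W\setminus\M$. Put
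$$
G_1=2^{-n(q-2)}|I|,\qquad \mathcal D=\mathcal W\cap\{G_\M<G_1\}.
$$
The boundary of $\mathcal D$ consists of the root, two ray segments and an equipotential arc.

If an irrational $\theta$ is close enough to $p/q$, then $p/q$ is one of its convergents. Apply Theorem~\ref{thm:ray} at a fixed potential not exceeding $G_1$, so that $\nu\ge q-2$, and let $\theta$ tend to $p/q$ from either side. We find that on both ray segments
\begin{equation}\label{eq:boundary}
\lambda=e^{2\pi i\tau},\qquad|\tau-p/q|\le\epsilon:=Cn(\log q)^{14}/q^2.
\end{equation}

The first $q-2$ digits $\eps_j$ of $t_-$ and $t_+$ agree, so $t_+-t_-\le G_1$. Hence the equipotential arc has length at most $2\pi$ in the hyperbolic metric of $\bbC\setminus\M$. Periodic points can be continued along every path in $\bbC\setminus\M$, and they remain repelling. Thus $\tau$ extends to a holomorphic map from the universal cover of $\bbC\setminus\M$ to the lower half-plane. By the Schwarz lemma, \eqref{eq:boundary} also holds on the arc, with a larger $C$.

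The function $\rho$ is bounded on $\mathcal D$, so the root may be disregarded in the maximum principle. We conclude that $|\rho e^{-2\pi ip/q}-1|\le e^{2\pi\epsilon}-1$ on $\mathcal D$. If $\epsilon\le1/100$, the theorem follows by taking the principal logarithm. Otherwise it follows from $0<\log|\rho|\le2\pi\epsilon$, on choosing $\arg\rho$ within $\pi$ of $2\pi p/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The multiplier is a proper algebraic map from the smooth curve of period $n$ orbits to $\bbC$. It has no critical values in $\overline\bbD$ (see~\cite{Mi2}, and~\cite{BG} with the references there). Hence it is a trivial covering over a larger disk. By Proposition~\ref{prop:wake}, the limb lifts to a connected subset of this curve that meets the closure of the lift of $W$. When $q$ is large in terms of $n$, Theorem~\ref{thmA} shows that this subset lies in one sheet of the covering, over a disk of radius $Cn(\log q)^{14}/q^2$ centered on the unit circle. On each of the finitely many sheets, $c$ is a Lipschitz function of the multiplier near $\overline\bbD$. The remaining values of $q$ are absorbed in $C_n$.
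\end{proof}

\section{Crossings and the continued fraction}\label{sec:crossings}

For the rest of the paper we work under the assumptions of Lemma~\ref{lem:key}. Let $p_j/q_j$ be the convergents of $\theta$. Thus $q_0=q_1=p_1=1$, $q_2\ge2$, and $q_{j+1}=\varkappa_jq_j+q_{j-1}$ with integers $\varkappa_j\ge1$. Put $\beta_j=q_j\theta-p_j$.

Let $\delta=2^{-2n}|I|$. Choose potentials $G_0\in[\delta,2\delta)$ and $G_*\in[2,4)$ of the form $2^{j+1/2}G(c)$, $j\in\bbZ$. Let $N_0$ be the number of points $z_j$ with potential below $G_0$, and let $N=\max(N_0,q_2)$. Since $q_2\le q\le\nu+2$, we have
\begin{equation}\label{eq:N}
\nu-2\le N_0\le\nu,\qquad N\le N_0+4,\qquad G(c)>2^{-nN_0}G_0\ge2^{-n(N+3)}.
\end{equation}

\subsection{Two hyperbolic metrics}
Define
$$
U=\hat U\cap\{G<G_*\},\qquad X=\{G<\sqrt2\,G_*\}\setminus\{f^{\circ j}(c):j\ge0\}.
$$
The domain $U$ is simply connected, it lies in $X$, and it is mapped into itself by $g$ and $h$. Lengths in the hyperbolic metrics of $U$ and $X$ will be called $U$-lengths and $X$-lengths. For $x,x'\in U$, let $[x,x']$ be the hyperbolic geodesic in $U$, and let $d_U(x,x')$ be its $U$-length. Let $d_X(x,x')$ be the infimum of the $X$-lengths of paths \emph{in $U$} from $x$ to $x'$.

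A \textit{word} $w$ in the letters $g,h$ stands for the corresponding composition, and $|w|$ is its number of letters. The images of $U$ under two words are disjoint unless one word is a prefix of the other. We call a word \textit{thin} if it has at least $N/10$ suffixes, none of which is a prefix of another.

\begin{lemma}\label{lem:LA}
Let $\Omega$ be a simply connected hyperbolic domain, and let $\mu$ be a conformal metric on $\Omega$ whose density has subharmonic logarithm. Then a hyperbolic geodesic segment of length $l$ in $\Omega$ has $\mu$-length at most $(l\cdot\area_\mu\Omega)^{1/2}$.
\end{lemma}
\begin{proof}
We may assume that $\Omega=\{|\Im z|<\pi/2\}$ and that the segment is $[0,l]$. The sub-mean value inequality on unit disks gives $\int_0^l\mu^2\,dx\le\area_\mu\Omega$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

In particular, $|\xi(x)-\xi(x')|^2\le d_U(x,x')$ for every holomorphic function $\xi$ on $U$ with $\iint|\xi'|^2\le1$. Conversely, for given $x$ and $x'$ there is such a function with
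\begin{equation}\label{eq:Dirichlet}
\pi|\xi(x)-\xi(x')|^2\ge d_U(x,x')-2.
\end{equation}
Indeed, for the points $0$ and $r\in(0,1)$ in $\bbD$ one can take a multiple of $\log(1-rz)$.

\begin{lemma}\label{lem:metrics}
\textup{(i)} Words increase neither $U$-lengths nor $X$-lengths. The $X$-length of a path in $U$ is at most its $U$-length.

\textup{(ii)} The $X$-area of $U$ is at most $CnN$.

\textup{(iii)} If $|w|\ge N+6$, then $d_U(wx,wx')\le d_X(x,x')$.

\textup{(iv)} If $w$ is thin, then the path $w[x,x']$ has $X$-length at most $C(n\,d_U(x,x'))^{1/2}$.
\end{lemma}
\begin{proof}
For every $k$, the map $F^{\circ k}\colon F^{-k}(X)\to X$ is a covering, and $F^{-k}(X)\subset X$. If $k\ge N+6$, then~\eqref{eq:N} gives $F^{-k}(X)\subset\{G<G(c)\}\subset U$. So (i) and (iii) follow from the Schwarz lemma.

By~\eqref{eq:N}, the surface $X$ is a disk with at most $n(N+6)$ punctures. It is the union of its convex core, which has area at most $2\pi n(N+6)$, and a funnel. The funnel carries the metric $dr^2+l^2\cosh^2r\,d\sigma^2$ with $r\ge0$, $\sigma\in\bbR/\bbZ$. Its area form is the differential of $l\sinh r\,d\sigma$, which has norm less than $1$ and vanishes for $r=0$. By Stokes' theorem, the part of $\{G<G_*\}$ in the funnel has area at most the $X$-length of the curve $\{G=G_*\}$. This length is bounded, since $X$ contains the annulus $\{G_*/\sqrt2<G<\sqrt2G_*\}$. This proves (ii).

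If $w$ is thin, then by (ii) it has a suffix $w'$ for which $w'(U)$ has $X$-area at most $Cn$. Apply Lemma~\ref{lem:LA} in $w'(U)$, and then apply (i) to the remaining letters of $w$.
\end{proof}

Let $\varphi$ be the Koenigs coordinate of $g$ at $\alpha$. It is univalent on $\hat U$, and $\varphi\circ g=\varphi/\lambda$. The multivalued function $\zeta=\frac1{2\pi i}\log\varphi$ projects $\hat U\setminus\{\alpha\}$ to the torus $\bbC/(\bbZ+\tau\bbZ)$, where $e^{2\pi i\tau}=\lambda$. This torus has area $|\Im\tau|$. Lengths in the metric $|d\zeta|$ will be called $\zeta$-lengths.

A simply connected domain $\Omega\subset U$ is \textit{wandering} if the sets $g^j(\Omega)$, $j\ge0$, are pairwise disjoint. For example, $h(U)$ is wandering, and so is the image of any wandering domain under a word. A wandering domain omits $\alpha$ and projects injectively to the torus. By Lemma~\ref{lem:LA}, a hyperbolic geodesic of length $l$ in a wandering domain satisfies
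\begin{equation}\label{eq:wandering}
\zeta\text{-length}\le(l\,|\Im\tau|)^{1/2}.
\end{equation}

\subsection{Construction of crossings}
Since $\theta>1/2$, we have $t\in A_1(I)$. Consider the intervals
$$
J_0=P^{-1}(0)=[t_0,A_0(t)],\qquad J_1=P^{-1}(1-\theta).
$$
Both lie to the left of $t$, and neither contains the angle of a slit in its interior. By~\eqref{eq:P},
\begin{equation}\label{eq:J}
A_0(J_0\cup J_1)\subset J_0,\qquad A_1(J_0)\subset J_1.
\end{equation}
Since $t-t_0\ge|I|/2$, both intervals have length at least $\delta/2$. The interval between them lies in $A_0(A_1(I))$, so its length is at most $\delta$.

Let $\Omega_i$ be the set of points of $\Sigma\cap U$ with angle in the interior of $J_i$. It is wandering, because $g$ shifts $P$ by $-\theta$ modulo $1$. Let $y\in\Omega_0$ and $y'\in\Omega_1$ be the points of potential $G_0$ whose angles are at distance $\delta/4$ from the interval between $J_0$ and $J_1$. By~\eqref{eq:J},
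$$
y,\ hy,\ hhy,\ hgy\in\Omega_0,\qquad y',\ ghy\in\Omega_1.
$$
In the coordinate $G+2\pi i\omega$, where $\omega$ is the angle, each $\Omega_i$ is a rectangle of bounded size. The listed points are at distance at least $2^{-5n-1}$ from its boundary, and their potentials do not exceed its width $2\pi|J_i|$. Hence their mutual hyperbolic distances in $\Omega_i$ are at most $Cn$. In particular,
\begin{equation}\label{eq:top}
d_U(y,hhy)\le Cn,\qquad d_U(y,hgy)\le Cn.
\end{equation}

Let $G_0'=2^{n(N-N_0)}G_0$. Exactly $N$ of the points $z_j$ have potential below $G_0'$. Define a path $\Gamma$ from $hy$ to $ghy$ as follows. It goes from $hy$ to $y$ along the geodesic of $\Omega_0$, and up the ray to the potential $G_0'$. It then follows the equipotential in $\Sigma$ to the ray through $y'$, descends to $y'$, and goes to $ghy$ along the geodesic of $\Omega_1$. The two ray segments are absent when $N=N_0$. We call the equipotential part the \textit{arc} of $\Gamma$. The rest of $\Gamma$ consists of two \textit{tails}, which lie in $\hat U$. The arc may cross slits.

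We pull $\Gamma$ back repeatedly by $F$. After $k<N$ steps the arc still lies in $\Sigma$, so it can be mapped by either $A_0$ or $A_1$. Each tail is then mapped by $g$ or $h$, according to Lemma~\ref{lem:angles}(ii). By the angles of the new arc we mean the images of the previous angles under $A_0$ or $A_1$.

\begin{definition}
A path obtained in $k\le N$ such steps is a \textit{crossing of generation $k$}. It has \textit{type} $(\beta;u,v)$ if its endpoints are $uy$ and $vy$, and if $P$ takes an integer value at the end of the arc nearer to $uy$ and changes by $-\beta$ along the arc.
\end{definition}

For instance, $\Gamma$ has type $(\beta_1;h,gh)$. We recall the best approximation property of convergents. For $j\ge2$ and $0\le i<\varkappa_j$,
\begin{equation}\label{eq:hit}
\min\{l\ge1:\ l\theta\text{ lies between $0$ and }-(\beta_{j-1}+i\beta_j)\text{ modulo }1\}=q_j.
\end{equation}
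Put $\psi_j=hg^{q_j-1}$.

\begin{lemma}\label{lem:moves}
Let $j\ge2$ and $0\le i<\varkappa_j$. A crossing of type $(\beta_{j-1}+i\beta_j;u,v)$ and generation $k\le N-q_j$ can be pulled back to crossings of generation $k+q_j$ and of types
$$
(\beta_j;\ \psi_jv,\ g^{q_j}u)\qquad\text{and}\qquad(\beta_{j-1}+(i+1)\beta_j;\ \psi_ju,\ g^{q_j}v).
$$
\end{lemma}
\begin{proof}
As long as the angles of the arc avoid $t$, one of the two pull-backs maps both tails by $g$ and shifts $P$ by $-\theta$ modulo $1$. By~\eqref{eq:hit}, this can be done $q_j-1$ times, after which the range $[x_-,x_+]$ of $P$ on the arc contains $\theta$ in its interior. Now $A_0$ maps the left tail by $h$ and the right tail by $g$, and by~\eqref{eq:P} the new range is $[0,x_+-\theta]$. Similarly, $A_1$ maps the left tail by $g$ and the right tail by $h$, and the new range is $[x_-+1-\theta,1]$. These are the two required crossings.
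\end{proof}

Define words and integers by $u_0=u_1=h$, $v_1=gh$, $k_1=0$, and
$$
u_j=\psi_jv_{j-1},\qquad v_j=g^{q_j}u_{j-1},\qquad k_j=k_{j-1}+q_j\qquad(j\ge2).
$$
Every $u_j$ begins with $h$. The words $u_j$ and $v_j$ together contain $j+1$ letters $h$. Induction gives $k_{j-1}\le q_j+q_{j-1}-3$ for $j\ge2$.

Since $N\ge q_2$, there is $m\ge2$ with $k_m\le N<k_{m+1}$, and $m\le C\log N$. We set
\begin{gather*}
a=q_m,\qquad a'=p_m,\qquad \psi=\psi_m,\qquad s=\min\Big(\varkappa_m,\Big\lfloor\frac{N-k_{m-1}}a\Big\rfloor\Big)\ge1,\\
b=q_{m-1}+sa,\qquad b'=p_{m-1}+sa'.
\end{gather*}
Then $ba'-ab'=\pm1$ and $a<b\le N+1$. Whichever term realizes the minimum, we have $N\le k_{m-1}+(s+1)a+q_{m-1}-1$. Since $q_{m-1}\le a-1$, this gives
\begin{equation}\label{eq:five}
N+6\le(s+4)a\le5sa.
\end{equation}

By Lemma~\ref{lem:moves}, for each $1\le j\le m$ there is a crossing of type $(\beta_j;u_j,v_j)$ and generation $k_j$. Take the one with $j=m$. Take also the one with $j=m-1$, and apply the second operation of Lemma~\ref{lem:moves} to it $s$ times. We obtain two crossings:
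\begin{align*}
&\Gamma_a\text{ of type }(a\theta-a';\ u_m,\ v_m)\text{ and generation }k_m,\\
&\Gamma_b\text{ of type }(b\theta-b';\ \psi^su_{m-1},\ g^{sa}v_{m-1})\text{ and generation }k_{m-1}+sa.
\end{align*}

\begin{lemma}\label{lem:short}
The paths $\Gamma_a$ and $\Gamma_b$ lie in $U\setminus\{\alpha\}$. Their $U$-lengths are at most $Cn$, and their $\zeta$-lengths are at most $C(n|\Im\tau|)^{1/2}$.
\end{lemma}
\begin{proof}
The parts that come from the geodesics of $\Omega_0$ and $\Omega_1$ are geodesics of length at most $Cn$ in wandering domains, so~\eqref{eq:wandering} applies to them. It remains to treat the middle part.

Suppose first that $N=N_0$, so that the middle part is the arc. Extend the arc of $\Gamma$ by the angle $\delta/4$ at both ends, and thicken it to the potentials between $G_0/\sqrt2$ and $\sqrt2G_0$. In the resulting open rectangle the arc has bounded hyperbolic length, and the range of $P$ is unchanged. Pull the rectangle back together with the arc. In generation $k$ it can meet only the slits from the points $z_l$ with $l\le N-k$ for which $\{l\theta\}$ is in the range of $P$. We check, using~\eqref{eq:hit}, that there are no such $l$:
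\begin{itemize}
\item For $\Gamma_a$, the least $l$ in the range is $q_{m+1}>N-k_m$.
\item For $\Gamma_b$ with $s<\varkappa_m$, it is $a>N-k_{m-1}-sa$.
\item For $\Gamma_b$ with $s=\varkappa_m$, it is $q_{m+2}$, while $N-k_{m-1}-sa<q_m+q_{m-1}$.
\end{itemize}
So the final rectangle lies in $U$. It is wandering, since the ratio of any two potentials in it is less than $2$. Both estimates follow.

Now suppose that $N>N_0$. Then $N=q_2$, $m=2$, $s=1$, and both crossings have generation $N$. The middle part therefore lies in $\{G\le G(c)/\sqrt2\}$, below all the slits. Measure it in the $f$-invariant metric $|d(G+2\pi i\omega)|/G$, and cut it into pieces of length at most $1/10$. Its potentials vary by a factor of at most $2^{4n}$, so we can do this with at most $Cn$ pieces, and with boundedly many in each dyadic range of potentials.

Take a point of a piece, and map it forward to a potential $G'\in[2G(c),4G(c))$. Pull back the disk of radius $G'/4$ around the image, in the coordinate $G+2\pi i\omega$. The ratio of any two potentials in this disk is less than $2$, so the pull-back passes through the critical point at most once. We obtain a wandering domain in $\{G<G(c)\}\subset U$, mapped onto the disk with degree at most $2$, in which the piece has bounded hyperbolic length. This bounds the $U$-length. The function $\log_2G$ is well defined modulo $n$ on the torus, so the projections of these domains have bounded overlap. The bound on the $\zeta$-length now follows from the sub-mean value and Cauchy--Schwarz inequalities.
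\end{proof}

\subsection{Increments of the linearizing coordinate}
We have $v_m=g^au_{m-1}$ and $g^{sa}v_{m-1}=g^bu_{m-2}$. So for $r\in\{a,b\}$, the crossing $\Gamma_r$ goes from a point $hx_r$ to a point $g^rhx_r'$, where $x_r,x_r'\in U$. Let $\eta_r$ be the concatenation of
$$
h[\alpha,x_r],\qquad\Gamma_r,\qquad g^rh[x_r',\alpha].
$$
It is a path from $h\alpha$ to $g^rh\alpha$ in $U\setminus\{\alpha\}$. We write $r'$ for $a'$ or $b'$ respectively.

\begin{lemma}\label{lem:winding}
One can choose $\tau$ with $e^{2\pi i\tau}=\lambda$ so that, for both values of $r$, the increment of $\zeta$ along $\eta_r$ equals $r'-r\tau$.
\end{lemma}
\begin{proof}
In this proof, a \textit{ray} is the part near infinity of an external ray that has angle in $(t_0,t_1)$ and contains no slit. Extend $P$ to a continuous non-decreasing function on $\bbR$ with $P(\omega+1)=P(\omega)+1$. In the universal cover of $\bbC\setminus\{\alpha\}$, each lift of a ray has a real angle. We call the value of $P$ at this angle the \textit{label} of the lift.

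Any two rays extend in $\hat U$ to arcs that meet only at $\alpha$. Since $g$ is an orientation-preserving embedding that fixes $\alpha$, its lifts preserve the order of lifted rays. By Lemma~\ref{lem:angles}(ii), there is therefore a lift $\hat g$ that acts on angles as $A_1-1$ on $(t_0,t)$ and as $A_0$ on $(t,t_1)$. By~\eqref{eq:P}, it lowers every label by $\theta$. Define $\tau$ by $\zeta\circ\hat g=\zeta-\tau$.

The $h$-images of rays have integer labels. Let $\gamma\subset\hat U$ be an arc from $\alpha$ to infinity that ends along the ray through $y$. The connected set $h(\hat U)$ is disjoint from $g(\gamma)$, so each lift of $h(\hat U)$ lies between two consecutive lifts of $g(\gamma)$. Hence all $h$-images of rays in one lift of $h(\hat U)$ have the same label $j$. Let $e_j$ be the lift of $h\alpha$ in it. Then $\zeta(e_j)=\zeta(e_0)+j$.

Deform $\Gamma$ by raising its arc to a large potential, and by moving its tails, over $J_0$ and $J_1$, onto the rays through $hy$ and $ghy$. This deformation pulls back to a homotopy of $\Gamma_r$ in the basin of infinity. After it, the tails of $\Gamma_r$ lie in $h(\hat U)$ and $g^rh(\hat U)$. Lift $\eta_r$ starting from $e_0$. Along the arc, the label changes from $0$ to $r'-r\theta$. So the lifted path ends at $\hat g^r(e_{r'})$, where $\zeta=\zeta(e_0)+r'-r\tau$.
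\end{proof}

\section{Bounds on hyperbolic distances}\label{sec:distances}

It remains to bound the lengths of the paths $\eta_r$. Put
$$
R=\frac{d_U(\alpha,h\alpha)}n+\log N,\qquad \ell=\log N+(\log R)^2,\qquad \Lambda=n\sqrt{\ell R}.
$$
We will show that $nR\le C\ell^5(n+d_X(\alpha,h\alpha))$ and $d_X(\alpha,h\alpha)\le C\ell\Lambda$. Together these inequalities bound $R$.

The following remark will be used repeatedly. Since $g\alpha=\alpha$, for any pseudometric $\Delta$ on $U$ and any words $w,v$ we have
\begin{equation}\label{eq:chain}
\Delta(w\alpha,wv\alpha)\le\sum_{v'}\Delta(wv'\alpha,wv'h\alpha),
\end{equation}
where $v'h$ runs over the prefixes of $v$ that end in $h$. If $v$ is a suffix of $u_j$ or $v_j$ with $j\le m$, the sum has at most $m+1\le C\ell$ terms.

\subsection{Distances in $U$}
We first compare the distance from $\alpha$ to $y$ with the distances in~\eqref{eq:chain}.

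\begin{lemma}\label{lem:choice}
Let $\Delta$ be a pseudometric and $\mu$ a finite measure on $U$. Suppose that for every word $v$ and every $e\in\{hh,hg\}$,
$$
\Delta(v\alpha,vh\alpha)\le M,\qquad\Delta(vy,vey)\le M,\qquad\Delta(v\alpha,vy)^2\le\mu(v(U))\,d_U(\alpha,y).
$$
Then for every integer $K\ge1$,
$$
\Delta(\alpha,y)\le3KM+\big(2^{-K}\mu(U)\,d_U(\alpha,y)\big)^{1/2}.
$$
\end{lemma}
\begin{proof}
The sets $hh(U)$ and $hg(U)$ are disjoint. So we can choose $e_1,\dots,e_K\in\{hh,hg\}$ one after another so that the word $v=e_1\cdots e_K$ satisfies $\mu(v(U))\le2^{-K}\mu(U)$. Then $\Delta(\alpha,v\alpha)\le2KM$ by~\eqref{eq:chain}, and $\Delta(y,vy)\le KM$. The third assumption bounds $\Delta(v\alpha,vy)$.
\end{proof}

For $k\ge0$ define
$$
\Phi(k)=n+\sup_{|w|\ge k}d_U(w\alpha,wh\alpha).
$$
This function is non-increasing, and $\Phi(0)=n+d_U(\alpha,h\alpha)\le nR$.

\begin{lemma}\label{lem:legs}
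We have $d_U(\alpha,y)\le CnR$. If $|w|\ge k$, then $d_U(w\alpha,wy)\le C\ell\,\Phi(k)$.
\end{lemma}
\begin{proof}
Choose $\xi$ as in~\eqref{eq:Dirichlet} for the points $w\alpha$ and $wy$. Let $\Delta(x,x')=|\xi(wx)-\xi(wx')|$, and let $\mu$ be the measure with density $|(\xi\circ w)'|^2$, so that $\mu(U)\le1$. By Lemma~\ref{lem:LA} and~\eqref{eq:top}, the assumptions of Lemma~\ref{lem:choice} hold with $M=C\Phi(k)^{1/2}$.

For the empty word $w$, take $K=4$. The last term in Lemma~\ref{lem:choice} is then at most $\frac14d_U(\alpha,y)^{1/2}$. Since $\frac14<\pi^{-1/2}$, inequality~\eqref{eq:Dirichlet} allows us to absorb it, and we get the first assertion. For a general $w$, take $K=\lceil\log_2R\rceil$. By the first assertion, the last term is now at most $C\sqrt n$. Hence $d_U(w\alpha,wy)\le C(\log R)^2\Phi(k)$.
\end{proof}

Together with~\eqref{eq:chain}, Lemma~\ref{lem:legs} shows that if $v$ is a suffix of $u_j$ or $v_j$ with $j\le m$, then
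\begin{equation}\label{eq:light}
d_U(\alpha,vy)\le Cn\ell R,\qquad d_U(w\alpha,wvy)\le C\ell\,\Phi(|w|)\quad\text{for every word }w.
\end{equation}

\begin{lemma}\label{lem:unroll}
We have $d_U(\alpha,h\alpha)\le C\ell^5(n+d_X(\alpha,h\alpha))$. Moreover, for $r\in\{a,b\}$,
\begin{equation}\label{eq:ends}
d_U(\alpha,x_r)\le Cn\ell R,\qquad d_U(\alpha,x_r')\le Cn\ell R.
\end{equation}
\end{lemma}
\begin{proof}
Consider the sequence of points
\begin{equation}\label{eq:route}
\alpha=g^{sa}\alpha,\qquad g^{sa}v_{m-1}y,\qquad\psi^su_{m-1}y,\qquad\psi^s\alpha.
\end{equation}
The two middle points are joined by $\Gamma_b$, and $|\psi^s|=sa$. Apply a word $w$ with $|w|\ge k$ to this sequence. By~\eqref{eq:light} and Lemma~\ref{lem:short},
$$
d_U(w\alpha,w\psi^s\alpha)\le C\ell\,\Phi(k+sa).
$$
Since $h\alpha=\psi\alpha$, for any pseudometric $\Delta$ we have
\begin{multline}\label{eq:three}
\Delta(w\alpha,wh\alpha)\le\Delta(w\alpha,w\psi^s\alpha)+\Delta(w\psi^s\alpha,w\psi^sh\alpha)\\
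+\Delta(w\psi\,\psi^s\alpha,w\psi\,\alpha).
\end{multline}
Taking $\Delta=d_U$, we obtain $\Phi(k)\le C\ell\,\Phi(k+sa)$. Apply this five times. By~\eqref{eq:five} and Lemma~\ref{lem:metrics}(iii), we have $\Phi(5sa)\le n+d_X(\alpha,h\alpha)$, and the first assertion follows.

For $x_a$, $x_a'$ and $x_b'$, the bound~\eqref{eq:ends} is a case of~\eqref{eq:light}. The sequence~\eqref{eq:route} also gives $d_U(\alpha,\psi^s\alpha)\le Cn\ell R$. Since $d_U(\psi^{s-1}\alpha,\psi^s\alpha)\le nR$, the same bound holds for $\psi^{s-1}\alpha$. Finally, $x_b=g^{a-1}\psi^{s-1}u_{m-1}y$, so
$$
d_U(\alpha,x_b)\le d_U(\alpha,\psi^{s-1}\alpha)+d_U(\alpha,u_{m-1}y)\le Cn\ell R.\qedhere
$$
\end{proof}

\subsection{Distances in $X$}
By Lemma~\ref{lem:metrics}(iv), a thin word maps a geodesic of $U$-length at most $Cn\ell R$ to a path of $X$-length at most $C\Lambda$. Powers of $g$ need not be thin, so paths that start at $\alpha$ require a separate argument.

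\begin{lemma}\label{lem:center}
If $i\ge N/5$ and $d_U(\alpha,x)\le Cn\ell R$, then $d_X(\alpha,g^ihx)\le C\Lambda$.
\end{lemma}
\begin{proof}
For $i\ge N/5$ the word $g^ih$ is thin. Hence it suffices to treat the case $x=\alpha$. For the same reason, \eqref{eq:ends} and Lemma~\ref{lem:short} show that the paths $g^i\eta_a$ and $g^i\eta_b$ have $X$-length at most $C\Lambda$. They join $g^ih\alpha$ to $g^{i+a}h\alpha$ and to $g^{i+b}h\alpha$.

We form a closed curve with vertices $g^ih\alpha$, $b\le i<2b+a$. From a vertex with $i<2b$ we follow $g^i\eta_a$, and from a vertex with $i\ge2b$ we follow $g^{i-b}\eta_b$ backwards. Since $a$ and $b$ are coprime, the curve closes after $b$ steps of the first kind and $a$ steps of the second. By Lemma~\ref{lem:winding}, the increment of $\zeta$ along it is
$$
b(a'-a\tau)-a(b'-b\tau)=\pm1.
$$
So the curve winds once around $\alpha$. Its $X$-length is at most $CN\Lambda$.

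Lift $U$ to the universal cover of $X$, and let $D$ be the largest hyperbolic disk centered at the lift of $\alpha$ that is disjoint from the lifted curve. The curve winds around $D$, so $D$ lies in the lift of the simply connected domain $U$. The circumference of $D$ is at most the length of the curve, so its radius is at most $\log(CN\Lambda)\le C\Lambda$. Consequently $d_X(\alpha,g^ih\alpha)\le C\Lambda$ for some $i<3b$. By Lemma~\ref{lem:metrics}(i), this holds for all $i\ge3b$. For any $i\ge N/5$, we pass from $i$ to $i+3b$ along three images of $\eta_b$.
\end{proof}

\begin{lemma}\label{lem:X}
We have $d_X(\alpha,h\alpha)\le C\ell\Lambda$.
\end{lemma}
\begin{proof}
The crossing $\Gamma_a$ joins the points
\begin{equation}\label{eq:Ga}
v_my=g^a(u_{m-1}y)\qquad\text{and}\qquad u_my=hg^a(g^{q_{m-1}-1}u_{m-2}y).
\end{equation}
By~\eqref{eq:light}, the points in parentheses are within $d_U$-distance $Cn\ell R$ of $\alpha$.

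Suppose that $s=1$. Then $a\ge N/5$, and the words $u_{m-1}$ and $u_{m-2}$ begin with $h$. Lemmas~\ref{lem:center} and~\ref{lem:metrics}(i) give $d_X(\alpha,v_my)\le C\Lambda$ and $d_X(h\alpha,u_my)\le C\Lambda$. Adding the length of $\Gamma_a$, we get $d_X(\alpha,h\alpha)\le C\Lambda$.

Suppose that $s\ge2$. We claim that $\psi^sv$ is thin whenever $v$ contains $g^a$. Indeed, the block $g^a$ does not occur before the last letter $h$ of $\psi^s$. Consider the suffixes of $\psi^sv$ that start at or before this letter. There are $(s-1)a+1\ge N/10$ of them, and the first occurrence of $g^a$ has a different position in each. So none of them is a prefix of another.

Now let $v$ be any word, and apply $\psi^sv$ to the sequence $\alpha$, $v_my$, $u_my$, $h\alpha$. The words $\psi^svg^a$ and $\psi^svhg^a$ are thin. So~\eqref{eq:Ga} and Lemma~\ref{lem:short} give
\begin{equation}\label{eq:links}
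d_X(\psi^sv\alpha,\psi^svh\alpha)\le C\Lambda.
\end{equation}

Let $w=\psi^su_{m-1}$. Apply Lemma~\ref{lem:choice} with $\Delta(x,x')=d_X(wx,wx')$, with $\mu$ the pull-back of the $X$-area by $w$, and with $K=\lceil\log_2N\rceil$. Its assumptions hold with $M=C\Lambda$, by~\eqref{eq:links}, \eqref{eq:top} and Lemma~\ref{lem:LA}. Since $\mu(U)\le CnN$ and $d_U(\alpha,y)\le CnR$, we get $d_X(w\alpha,wy)\le C\ell\Lambda$.

By~\eqref{eq:chain} and~\eqref{eq:links}, we also have $d_X(\psi^s\alpha,w\alpha)\le C\ell\Lambda$. The crossing $\Gamma_b$ joins $wy$ to $g^bhx_b'$, and $d_X(\alpha,g^bhx_b')\le C\Lambda$ by Lemma~\ref{lem:center}. Therefore $d_X(\alpha,\psi^s\alpha)\le C\ell\Lambda$. It remains to use~\eqref{eq:three} for the empty word and $\Delta=d_X$. Its middle term is bounded by~\eqref{eq:links}, and its last term does not exceed the first.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
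By Lemmas~\ref{lem:unroll} and~\ref{lem:X}, we have $R\le C\ell^{13/2}R^{1/2}$. In other words,
$$
R\le C\big(\log N+(\log R)^2\big)^{13}.
$$
It follows that $R\le C(\log N)^{13}$ and $\ell\le C\log N$.

The first and the last parts of $\eta_b$ are geodesics in the wandering domains $h(U)$ and $g^bh(U)$. By~\eqref{eq:ends}, their lengths there are at most $Cn\ell R$. Hence~\eqref{eq:wandering} and Lemmas~\ref{lem:short} and~\ref{lem:winding} give
$$
|b'-b\tau|^2\le Cn\ell R\,|\Im\tau|\le Cn(\log\nu)^{14}|\Im\tau|.
$$
By~\eqref{eq:N} and~\eqref{eq:five}, we have $b\ge\nu/5$.

Finally, we estimate $|b\theta-b'|=|\beta_{m+1}|+(\varkappa_m-s)|\beta_m|$. If $q_{m+1}>N+4$, then $q_m\ge q$, because $q\le\nu+2\le N+4$. In this case $|b\theta-b'|\le|\beta_{m-1}|\le1/q$. If $q_{m+1}\le N+4$, then $N-k_{m-1}\ge(\varkappa_m-1)a-1$, so $s\ge\varkappa_m-2$. In this case $|b\theta-b'|\le3|\beta_m|\le3/q_{m+1}\le3/b\le C/q$. In both cases $|\theta-b'/b|\le C/(q\nu)$.
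\end{proof}

\end{document}
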